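# Lanford's theorem for granular gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear inelastic Boltzmann equation from the deterministic dynamics of inelastic hard spheres in the Boltzmann–Grad limit. The result holds in every dimension $d\ge2$, for arbitrary restitution coefficients, and for mixtures. It covers a short time for general data and all times for a rare cloud in vacuum. We also show that for $d\ge3$ and strong inelasticity, inelastic collapse occurs with probability tending to one. The limit is therefore taken through the collapses.

## 1. Introduction

A granular gas consists of hard spheres that lose energy when they collide. Its kinetic theory rests on the inelastic Boltzmann equation. Deriving this equation from the particle dynamics has been an open problem. In the words of Dolmaire and Velázquez [8], "an analogous version of Lanford's theorem for inelastic hard spheres is missing". See also the recent account in [4].

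There are two obstacles.

* *Inelastic collapse.* Infinitely many collisions can occur in finite time, for a set of data of positive measure [8, 19]. The classical dynamics then stops.
* *Loss of Liouville's theorem.* Collisions contract phase volume, and their number is unbounded. The sup-norm estimates of Lanford's proof are lost.

**Previous results.** For elastic spheres, Lanford [14] proved short-time validity, and Illner and Pulvirenti [12] proved global validity for a rare cloud in vacuum. Ampatzoglou, Miller and Pavlović [1] treated mixtures. Deng, Hani and Ma [5] reached the whole lifespan of a regular solution. Recent extensions cover short-range potentials [6, 17] and singular data [18]. All of these concern conservative dynamics.

For dissipative dynamics, the best result I know is that of Dolmaire and Nota [7]. They derive the *linear* inelastic equation for a particle among fixed scatterers. A nonlinear, spatially homogeneous inelastic equation was derived from a *stochastic* Kac-type model in [15]. Inelastic BBGKY hierarchies are surveyed in [10]. A global flow for a different collision law, which has no collapse, is constructed in [9].

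**What is new.** Theorem 2 gives the inelastic versions of both Lanford's theorem and the Illner–Pulvirenti theorem, with convergence in total variation. The restitution coefficient is any measurable function of the impact speed with values in $[0,1]$. The time of validity does not depend on it. Theorem 3 shows that such a result cannot be obtained by discarding the initial data that lead to collapse. I do not obtain a rate of convergence, or the analogue of [5] for large data and long times.

**Method.** The key idea of [1] is to describe non-identical particles by *mixed marginals*. These solve a hierarchy in which each term adds one particle of a specified species, with its own mass and contact geometry.

We apply this idea with a continuum of species. A "particle" is a whole dynamical cluster of spheres. Its position and velocity are those of its centre of mass, and its species is its history of mergers. Dissipation and collapse then happen inside a particle, while its centre of mass moves freely and preserves Lebesgue measure. The resulting hierarchy contains no collision Jacobian and never counts collisions.

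Dynamical clusters go back to Sinai. Their parametrisation by successive mergers is adapted from the elastic cluster expansion of Bodineau, Gallagher, Saint-Raymond and Simonella [3].

## 2. Model and results

### The dynamics

Fix $d\ge2$ and a finite set $\mathcal S$. A sphere of type $a\in\mathcal S$ has mass $m_a>0$ and diameter $\varepsilon\sigma_a>0$. Put
$$\sigma_{ab}=(\sigma_a+\sigma_b)/2,\qquad \mu=\varepsilon^{1-d}.$$
The state of a sphere is $z=(x,v,a)\in\mathbb R^{2d}\times\mathcal S$, and $dz$ is Lebesgue measure times counting measure. We abbreviate $m_{a_i}$ to $m_i$, and so on. Let $\mathcal D$ be the set of finite configurations with $|x_i-x_j|>\varepsilon\sigma_{ij}$ for all $i\ne j$.

Let $r_{ab}=r_{ba}:[0,\infty)\to[0,1]$ be Borel functions. If $x_j=x_i+\varepsilon\sigma_{ij}\omega$ with $|\omega|=1$ and $q=(v_i-v_j)\cdot\omega\ge0$, a binary collision gives
$$v_i'=v_i-\frac{m_j(1+r_{ij}(q))}{m_i+m_j}\,q\,\omega,\qquad v_j'=v_j+\frac{m_i(1+r_{ij}(q))}{m_i+m_j}\,q\,\omega. \tag{1}$$

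For multiple contacts we use Moreau's impact law [16]. A *group* is a connected component of the graph of touching spheres. For its velocity vector $\mathbf v$, let
$$\mathcal T=\{\mathbf v:\ (v_i-v_j)\cdot(x_i-x_j)\ge0\text{ for all touching pairs}\}.$$
Let $P$ be the projection onto $\mathcal T$ in the norm $\|\mathbf v\|^2=\sum m_i|v_i|^2$. The law is
$$\mathbf v^+=\mathbf v^-+(1+r)(P\mathbf v^--\mathbf v^-). \tag{2}$$
For two spheres we take $r=r_{ij}(q)$, which gives (1). For larger groups we take any fixed $r\in[0,1]$.

A *motion* is a path of non-overlapping configurations with $x_i(t)=x_i(0)+\int_0^tv_i$, whose velocities are right-continuous and locally of bounded variation, and which satisfies the following.

* $m_i\,dv_i=\sum_j(x_i-x_j)\,d\lambda_{ij}$, where $\lambda_{ij}=\lambda_{ji}\ge0$ are Radon measures carried by the times at which $i$ and $j$ touch.
* At every time $t>0$, (2) holds in every group.

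A motion coincides with the classical dynamics as long as the latter is defined.

**Theorem 1.** *Every $Z\in\mathcal D$ starts a motion on $[0,\infty)$, which is unique on every interval $[0,t)$. Moreover:*

*(a) The flow is Borel. It commutes with relabelling and with the Galilean maps $(x_i,v_i)\mapsto(x_i+X+tV,\,v_i+V)$.*

*(b) The kinetic energy is nonincreasing.*

*(c) The velocities are locally constant outside a closed countable set of times.*

*(d) Split $Z$ into parts. Suppose that different parts do not touch before time $t$, either in the joint motion or in their separate motions. Then the joint and separate motions agree on $[0,t)$.*

This is in the spirit of Ballard's theory [2]. We give a short direct proof that needs no independence of the contact constraints. Only properties (a)–(d) are used later, so Theorems 2 and 3 also hold for any other continuation of the classical dynamics with these properties.

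### The kinetic limit

The initial configuration is random. The probability of having exactly $n$ spheres, located in $dZ$, is $W^\varepsilon(Z)\,dZ/n!$. Here $W^\varepsilon$ is symmetric, Borel, and zero outside $\mathcal D$. For $Z$ with $n$ spheres, put
$$\rho^\varepsilon(Z)=\mu^{-n}\sum_{p\ge0}\frac1{p!}\int W^\varepsilon(Z,Y)\,dY,$$
where $Y$ has $p$ spheres. We make Lanford's hypotheses, with a parameter $\alpha\in\{0,1\}$.

**(H)** There are $A,\beta>0$ such that $\rho^\varepsilon(Z)\le\prod_iAe^{-\beta(\alpha|x_i|^2+|v_i|^2)}$ for all $Z$ and $\varepsilon$. There is a continuous $f_0$ such that $\rho^\varepsilon\to f_0^{\otimes n}$ locally uniformly on configurations with distinct positions.

Every continuous $f_0$ with $0\le f_0\le Ae^{-\beta(\alpha|x|^2+|v|^2)}$ arises in this way. This includes spatially homogeneous data when $\alpha=0$. Indeed, take
$$W^\varepsilon(Z)\propto\mu^n\,\mathbf 1_{\mathcal D}(Z)\prod_if_0(z_i)\mathbf 1_{|x_i|\le1/\varepsilon}.$$
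Then $\rho^\varepsilon(Z)$ equals $\mathbf 1_{\mathcal D}(Z)\prod_i f_0(z_i)\mathbf 1_{|x_i|\le1/\varepsilon}$ times the probability that no sphere of the gas meets a sphere of $Z$. That probability lies in $[1-Cn\varepsilon,1]$.

Define measures $\rho_k^\varepsilon(t)$ by
$$\int\varphi\,d\rho^\varepsilon_k(t)=\mu^{-k}\,\mathbb E\sum_{i_1,\dots,i_k\text{ distinct}}\varphi(z_{i_1}(t),\dots,z_{i_k}(t)).$$

The inelastic Boltzmann equation is $\partial_tf+v\cdot\nabla_xf=Q(f)$, where
$$\langle Q(f),\varphi\rangle=\sum_{a,b}\sigma_{ab}^{d-1}\int((v-v_*)\cdot\omega)_+\,f(x,v,a)f(x,v_*,b)\,[\varphi(x,v',a)-\varphi(x,v,a)]\,d\omega\,dv_*\,dv\,dx$$
and $v'$ is given by (1). We use the mild form: for every $t$ and every bounded Borel $\varphi$ with compact support,
$$\int f(t)\varphi=\int f_0\varphi_0+\int_0^t\langle Q(f(s)),\varphi_s\rangle\,ds,\qquad\varphi_s(x,v,a)=\varphi(x+(t-s)v,v,a). \tag{3}$$

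Put
$$h(s)=(1+\alpha s^2)^{-d/2},\qquad\Lambda(T)=\int_0^Th(s)\,ds.$$
If $T=\infty$, read $[0,T]$ as $[0,\infty)$. Let $B$ be any ball if $\alpha=0$, and let $B=\mathbb R^d$ if $\alpha=1$.

**Theorem 2.** *There is $c_*>0$, depending only on $d$, $\beta$ and $(m_a,\sigma_a)_{a\in\mathcal S}$, with the following property. Assume (H) and $A\Lambda(T)\le c_*$. Then:*

*(i) Equation (3) has a solution on $[0,T]$ with $0\le f\le Ce^{-\beta'(\alpha|x-tv|^2+|v|^2)}$ for some $C,\beta'>0$. It is unique among nonnegative solutions with a uniform Gaussian bound in $v$.*

*(ii) For every $k$,*
$$\lim_{\varepsilon\to0}\ \sup_{t\in[0,T]}\ \big|\rho_k^\varepsilon(t)-f(t)^{\otimes k}\big|\big(\{x_1,\dots,x_k\in B\}\big)=0.$$

*(iii) Call a sphere exceptional if during $[0,T]$ it touches two spheres at once, or touches the same sphere at two different times. The expected number of exceptional spheres starting in $B$ is $o(\mu)$.*

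*In particular, one can take $T=\infty$ when $\alpha=1$ and $A$ is small.*

The cases $k=1,2$ of (ii) give the law of large numbers for the empirical measure.

**Theorem 3.** *Let $d\ge3$. Take identical spheres of diameter $\varepsilon$ with constant restitution coefficient $0<r\le1/100$. Assume (H) with $f_0\not\equiv0$. For every $t>0$, the probability of an inelastic collapse before time $t$ tends to $1$.*

## 3. Proof of Theorem 1

**One impact.** The left velocity of a non-overlapping path lies in $-\mathcal T$. Hence $\mathbf v^+=(1+r)P\mathbf v^--r\mathbf v^-\in\mathcal T$. Also
$$\|\mathbf v^+\|^2=\|P\mathbf v^-\|^2+r^2\|\mathbf v^--P\mathbf v^-\|^2\le\|\mathbf v^-\|^2.$$
The vector $P\mathbf v^--\mathbf v^-$ lies in the dual cone of $\mathcal T$. By Farkas' lemma, the jump is produced by nonnegative atoms of the $\lambda_{ij}$.

**Energy.** If the velocities are continuous at a time when $i$ and $j$ touch, then $(v_i-v_j)\cdot(x_i-x_j)=0$. So (2) is automatic at such times, and the non-atomic part of $\lambda$ does no work. The chain rule for functions of bounded variation gives (b).

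**Uniqueness.** Fix $t_0$ and put $u_{ij}=v_i(t_0)-v_j(t_0)$. If $i$ and $j$ touch at $t_0$, then $u_{ij}\cdot(x_i-x_j)\ge0$ at $t_0$. This quantity has right derivative $|u_{ij}|^2$ there, and it vanishes identically if $u_{ij}=0$. So it stays nonnegative for a short time. Other pairs do not touch near $t_0$. For $t>t_0$ close to $t_0$ we therefore have
$$\|\mathbf v(t)-\mathbf v(t_0)\|^2=\|\mathbf v(t)\|^2-\|\mathbf v(t_0)\|^2-2\sum_{i<j}\int_{(t_0,t]}u_{ij}\cdot(x_i-x_j)\,d\lambda_{ij}\le0.$$
Thus every motion is a free flight just after every time, which gives (c). Two motions that agree on $[0,t_0)$ agree at $t_0$ by (2), and hence slightly beyond. This proves uniqueness. Property (d) and the symmetries follow from uniqueness.

**Existence.** Suppose the maximal motion is defined on $[0,t_*)$ with $t_*<\infty$. The virial identity (compare [11]) reads
$$d\sum_im_ix_i\cdot v_i=\|\mathbf v\|^2dt+\sum_{i<j}\varepsilon^2\sigma_{ij}^2\,d\lambda_{ij}.$$
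Positions and velocities are bounded, so each $\lambda_{ij}$ has finite mass. Hence $\mathbf v(t_*-)$ exists. Apply (2) at $t_*$. Since $\mathbf v^+\in\mathcal T$, free flight creates no overlap for a short time. This contradicts maximality.

**Measurability.** Law (2) needs checking only at jump times, and these can be enumerated by Borel functions of the path. So being a motion is a Borel condition on the pair (path, $\lambda$). The solution map therefore has an analytic graph, and is Borel [13, Theorem 14.12]. ∎

From now on, a configuration outside $\mathcal D$ moves by free flight. This convention preserves (a)–(c). Limits in $\varepsilon$ are taken along an arbitrary sequence tending to $0$.

## 4. Clusters as species

The *$t$-clusters* of a configuration in $\mathcal D$ are the components of the graph of pairs that touch during $[0,t]$. Let $\tau(Z)$ be the first time at which $Z$, evolved alone, is a single cluster. Put $\tau(Z)=\infty$ if there is no such time or if $Z\notin\mathcal D$. Let $\kappa(Z,Z')$ be the first time at which $Z$ and $Z'$, evolved separately, touch or overlap. By (d),
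$$Z\subset Y\text{ is a $t$-cluster of }Y\iff\tau(Z)\le t\ \text{ and }\ \kappa(Z,Y\setminus Z)>t. \tag{4}$$

### Contact coordinates

Consider two finite families of paths as in (c), indexed by $i$ and by $j$. A *contact datum* is $c=(i,j,s,\omega,u)$ with $s>0$, $|\omega|=1$ and $u\cdot\omega>0$. Put
$$dc=\sigma_{ij}^{d-1}\,(u\cdot\omega)\,ds\,d\omega\,du,$$
with summation over $i$ and $j$.

Apply a Galilean map $g=(X,V)$ to the second family. There is exactly one $g=g(c)$ after which $x_j(s)-x_i(s)=\varepsilon\sigma_{ij}\omega$ and $v_i(s)-v_j(s)=u$. In terms of the original paths, it is given by
$$V=v_i(s)-v_j(s)-u,\qquad X+sV=x_i(s)-x_j(s)+\varepsilon\sigma_{ij}\omega. \tag{5}$$
Let $\kappa(g)$ be the first contact time of the two families. Call $c$ *first* if $\kappa(g(c))=s$ and $(i,j)$ is the lexicographically least pair between the families that touches at that time.

**Lemma 4.** *Each set $\{\kappa=s\}$ with $0<s<\infty$ is null. The map $c\mapsto g(c)$ sends the first data injectively onto almost all of $\{0<\kappa<\infty\}$, and it carries $dc$ to $\mu\,dg$.*

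*Proof.* For fixed $V$, the set $\{X:\kappa=s\}$ lies in finitely many spheres. This proves the first claim, and lets us discard the countable set of times in (c).

On each remaining time interval, (5) is smooth. At fixed $V$ we have $\partial_sX=u$, so the Jacobian is $(\varepsilon\sigma_{ij})^{d-1}|u\cdot\omega|$. A first contact has $u\cdot\omega\ge0$, and the image of $\{u\cdot\omega=0\}$ is null. Finally, $g$ determines its first datum. ∎

By Fubini's theorem, *ties are null*: if one family of paths and a time $s>0$ are fixed, the configurations that first touch this family at time $s$ have Lebesgue measure zero.

### Codes

We define the space $\Theta_n$ of *codes* of size $n$, together with a time $\tau(\theta)$ and a measure $d\theta$. Let $\Theta_1=\mathcal S$, with $\tau=0$ and counting measure. For $n\ge2$, a code is a triple $\theta=(\theta',\theta'',c)$, where:

* $\theta'\in\Theta_{n'}$ and $\theta''\in\Theta_{n''}$, with $n'+n''=n$;
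* $c=(i,j,s,\omega,u)$ is a contact datum, with $i$ a sphere of $\theta'$ and $j$ a sphere of $\theta''$;
* $s>\max(\tau(\theta'),\tau(\theta''))$.

Set
$$\tau(\theta)=s,\qquad d\theta=\tfrac12\,d\theta'\,d\theta''\,dc.$$
The *subcodes* of $\theta$ are $\theta$ itself and the subcodes of $\theta'$ and $\theta''$. There are $2n-1$ of them.

The space $\Theta=\bigsqcup_n\Theta_n$ is our set of species. Neither it nor its measure depends on $\varepsilon$ or on the restitution coefficients.

For $\gamma=(\theta,g)\in\Theta\times\mathbb R^{2d}$, put $d\gamma=d\theta\,dg$. We define an initial configuration $Z^\varepsilon(\gamma)$ whose centre of mass has position and velocity $g$. For $n=1$ this is clear. For $n\ge2$ it is the union of $Z^\varepsilon(\theta',g')$ and $Z^\varepsilon(\theta'',g'')$, where:

* $g''-g'=g(c)$ is computed by (5) from the motions of $Z^\varepsilon(\theta',0)$ and $Z^\varepsilon(\theta'',0)$;
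* the mass-weighted mean of $g'$ and $g''$ is $g$.

The motions used here are the true ones, and they may contain collapses.

Define $\Theta^\varepsilon\subset\Theta$ recursively. It contains $\Theta_1$. It contains $(\theta',\theta'',c)$ when $\theta',\theta''\in\Theta^\varepsilon$ and $c$ is first.

**Lemma 5.** *If $\theta\in\Theta^\varepsilon$, then $\tau(Z^\varepsilon(\gamma))=\tau(\theta)$. For every symmetric Borel function $\Phi\ge0$ of $n$ spheres,*
$$\frac{\mu^{n-1}}{n!}\int_{\tau(Z)<\infty}\Phi(Z)\,dZ=\int_{\theta\in\Theta_n\cap\Theta^\varepsilon}\Phi(Z^\varepsilon(\gamma))\,d\gamma.$$

*Proof.* We use induction on $n$. Let $n\ge2$ and $\tau(Z)=s<\infty$. Just before $s$, the partition of $Z$ into clusters is constant. If it has three or more blocks, then one block first touches two others at the same time $s$. This is a tie, so it occurs only on a null set.

Thus almost every such $Z$ splits, uniquely up to order, into $Z'$ and $Z''$ with
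$$\max(\tau(Z'),\tau(Z''))<\kappa(Z',Z'')<\infty.$$
Conversely, by (d), every such union has $\tau=\kappa(Z',Z'')$. So the left side equals
$$\frac\mu2\sum_{n'+n''=n}\frac{\mu^{n'-1}}{n'!}\,\frac{\mu^{n''-1}}{n''!}\int\Phi(Z',Z'')\,dZ'\,dZ'',$$
where the integral is over these pairs. Apply the induction hypothesis to $Z'$ and $Z''$. Change variables from $(g',g'')$ to $(g,g''-g')$, with Jacobian $1$. Then apply Lemma 4. ∎

### Almost every species has no recollision

Each $\gamma$ also defines a *point trajectory* $(z_i(t;\gamma))_{i\le n}$, for $t\ge0$. For $n=1$ it is free flight. For $n\ge2$, place the point trajectories of $\theta'$ and $\theta''$ as above, using (5) with $\varepsilon=0$. Follow them until time $s$, apply (1) to the pair $(i,j)$, and then let all points move freely.

Write $Z^0(\gamma)$ for the initial value. When $\varepsilon=0$, the word "motion" means this trajectory. Its energy is nonincreasing.

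Call $\theta$ *simple* if, for every subcode, two points of its trajectory meet only in the prescribed collisions.

**Lemma 6.** *Fix finitely many polygonal paths, called old, whose positions are distinct except at finitely many times. Place the point trajectory of $(\theta,0)$ relative to them by (5) with $\varepsilon=0$. For almost every $(\theta,c)$ with $\theta$ simple and $s>\tau(\theta)$, the only meeting of an old point and a new point is that of $i$ and $j$ at time $s$.*

*Proof.* Let $x_k$ be the old paths and $\xi_l$ the paths of $(\theta,0)$. We may assume that the $x_k(s)$ are distinct. A meeting at a time $t\ne s$ forces
$$V=\frac{x_k(t)-x_i(s)-\xi_l(t)+\xi_j(s)}{t-s}.$$
As $t$ varies, this describes locally Lipschitz curves. They are null sets because $d\ge2$.

A second meeting at time $s$ forces $\xi_l(s)-\xi_j(s)=x_k(s)-x_i(s)$ with $(k,l)\ne(i,j)$. For $k=i$ this contradicts simplicity. For $k\ne i$ the right side is a fixed vector $y\ne0$.

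Rotating all the vectors $\omega,u$ in a code preserves $d\theta$ and rotates $\xi$. So the sets $\{\theta:\xi_l(s)-\xi_j(s)=y'\}$ with $|y'|=|y|$ all have the same measure. They are disjoint and uncountably many, and $d\theta$ is $\sigma$-finite. Hence they are null. ∎

**Lemma 7.** *Almost every code is simple.*

*Proof.* By induction, assume that $\theta'$ and $\theta''$ are simple. By Lemma 6, it remains to consider the paths of $i$ and $j$ after time $s$.

Write $u=q\omega+u^\perp$ with $u^\perp\perp\omega$. Almost everywhere $u^\perp\ne0$, so $i$ and $j$ separate.

Let $k\ne i$ belong to $\theta'$, and work in the frame $g'=0$. Put $y=x_k(s)-x_i(s)\ne0$. It suffices that $v_i'$ and $v_j'$ avoid the line $v_k+\mathbb Ry$. By (1),
$$v_i'=v_i-\ell(q)\,\omega,\qquad v_j'=v_i-u^\perp+\tilde\ell(q)\,\omega,$$
for scalar functions $\ell>0$ and $\tilde\ell$. For fixed $q$, at most two values of $\omega$ put $v_i'$ on the line. For fixed $q$ and $\omega$ with $\omega\cdot y\ne0$, at most one value of $u^\perp$ puts $v_j'$ on it.

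The case of $k\ne j$ in $\theta''$ is symmetric. ∎

The $n-1$ prescribed collisions form a tree on the spheres. So there are unique vectors $\zeta_i$ with $\sum m_i\zeta_i=0$ and $\zeta_j-\zeta_i=\sigma_{ij}\omega$ at each collision. Call $(x_i(t)+\varepsilon\zeta_i,\,v_i(t))$ the *inflated trajectory*.

Call $\theta$ *$\varepsilon$-tame* if, for every subcode, the inflated trajectory has no contact or overlap except the prescribed collisions. In that case the inflated trajectory is a motion. Induction shows that it starts from $Z^\varepsilon(\gamma)$ and that $\theta\in\Theta^\varepsilon$.

**A simple code is $\varepsilon$-tame for all small $\varepsilon$.** To see this, note that near a prescribed collision the relative position is $\varepsilon\sigma_{ij}\omega-(t-s)u$ before $s$, and $\varepsilon\sigma_{ij}\omega-(t-s)u'$ after $s$. Here $u\cdot\omega>0$, $u'\cdot\omega\le0$ and $u'\ne0$. So its length exceeds $\varepsilon\sigma_{ij}$ for $t\ne s$. All other distances in the point trajectory are bounded below, because the paths have finitely many affine pieces.

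## 5. An estimate that ignores the internal dynamics

The dynamics depends only on mass ratios, so we may assume $3m_a\le\beta$ for all $a$. For $Z$ with $n$ spheres, put
$$H(Z)=\sum_im_i(\alpha|x_i|^2+|v_i|^2),\qquad w=n+H,\qquad G=A^ne^{-3H}.$$
Then $\rho^\varepsilon\le G$. Under unions, $w$ is additive and $G$ is multiplicative.

Write $|g|^2=\alpha|X|^2+|V|^2$. Let $M$ be the total mass of $\theta$, and put $H^\varepsilon(\theta)=H(Z^\varepsilon(\theta,0))$. Separating the centre of mass gives
$$H(Z^\varepsilon(\gamma))=M|g|^2+H^\varepsilon(\theta),\qquad H^\varepsilon(\theta)=H^\varepsilon(\theta')+H^\varepsilon(\theta'')+\bar m\,|g(c)|^2, \tag{6}$$
where $\bar m=M'M''/M\ge\frac12\min_am_a$.

In (5), varying $u$ changes $V$ and leaves $X+sV$ fixed. Along this variation, $|g|^2\ge(1+\alpha s^2)|V-V_*|^2$ for some fixed $V_*$. Hence, for $\lambda>0$,
$$\int(1+|V|)\,e^{-\lambda|g(c)|^2}\,du\le C_\lambda\,h(s). \tag{7}$$

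**Lemma 8.** *There is $K$, depending only on $d$ and $(m_a,\sigma_a)_{a\in\mathcal S}$, such that for all $\varepsilon\ge0$, $n\ge2$ and $0\le t_1\le t_2\le\infty$,*
$$\int_{\Theta_n}\mathbf 1_{t_1<\tau\le t_2}\,e^{-H^\varepsilon(\theta)}\,d\theta\le|\mathcal S|\,n^{-3}K^{n-1}\big(\Lambda(t_2)^{n-1}-\Lambda(t_1)^{n-1}\big).$$

*Proof.* Drop the superscript $\varepsilon$, and put $p(\theta)=\max\{1,H(\theta)/(4n)\}$. We first show that
$$\prod_{\vartheta\text{ subcode of }\theta}p(\vartheta)\le e^{H(\theta)/2}. \tag{8}$$

Fix $\lambda>0$, and consider the subcodes with $H(\vartheta)/n(\vartheta)\ge\lambda$. The maximal ones are disjoint. By (6), their total size is at most $H(\theta)/\lambda$. So there are at most $2H(\theta)/\lambda$ such subcodes in all.

It follows that the $k$-th largest of the numbers $H(\vartheta)/(4n(\vartheta))$ is at most $H(\theta)/(2k)$. The product in (8) is therefore at most $\max_k(H(\theta)/2)^k/k!$. This proves (8).

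Define $\Pi=1$ on $\Theta_1$, and
$$\Pi(\theta)=\Pi(\theta')\,\Pi(\theta'')\,\frac{e^{-\bar m|g(c)|^2/2}}{p(\theta')\,p(\theta'')}.$$
By (6) and (8), $e^{-H}\le\Pi$. We prove the bound for $\Pi$.

In the motion of $Z^\varepsilon(\theta',0)$, the energy bound gives
$$\sum_i|v_i(s)|\le C\sqrt{n'H(\theta')}\le Cn'p(\theta').$$
The same holds for $\theta''$. Also $|u|\le|v_i(s)|+|v_j(s)|+|V|$. By (7),
$$\sum_{i,j}\sigma_{ij}^{d-1}\int(u\cdot\omega)_+\,e^{-\bar m|g(c)|^2/2}\,d\omega\,du\le C\,h(s)\,n'n''\,p(\theta')p(\theta'').$$
So the functions $b_n(t)=\int_{\Theta_n}\mathbf 1_{\tau\le t}\,\Pi\,d\theta$ satisfy $b_1=|\mathcal S|$ and
$$b_n(t_2)-b_n(t_1)\le C\sum_{n'+n''=n}\int_{t_1}^{t_2}n'b_{n'}(s)\,n''b_{n''}(s)\,h(s)\,ds.$$

Insert the induction hypothesis $b_k\le|\mathcal S|k^{-3}(K\Lambda)^{k-1}$ for $k<n$. We have $\sum(n'n'')^{-2}\le14n^{-2}$, and $h\Lambda^{n-2}$ is the derivative of $\Lambda^{n-1}/(n-1)$. The induction closes with $K=28C|\mathcal S|$. ∎

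Set $c_*=1/(2e^2K)$, and assume $A\Lambda(T)\le c_*$ from now on. Constants may now depend on $A$. With $N^\varepsilon(\theta)=(e^2A)^ne^{-H^\varepsilon(\theta)}$, equation (6) and Lemma 8 give
$$(Ge^{2w})(Z^\varepsilon(\gamma))=N^\varepsilon(\theta)\,e^{-M|g|^2},\qquad\sup_{\varepsilon\ge0}\int_{\tau\le T}N^\varepsilon d\theta<\infty,\qquad\lim_{R\to\infty}\sup_{\varepsilon\ge0}\int_{R<\tau\le T}N^\varepsilon d\theta=0. \tag{9}$$

**Lemma 9.** *Let $\varepsilon\ge0$. Let $\mathbf Z$ be a finite list of configurations, each evolved separately. Put $Z'=Z^\varepsilon(\theta,g(c))$, where $g(c)$ is computed relative to $\mathbf Z$. For every Borel $\psi\ge0$,*
$$\int\mathbf 1_{\tau(\theta)\le s\le T}\,\psi(s)\,(Ge^w)(Z')\,d\theta\,dc\le C\,w(\mathbf Z)\int_0^T\psi(s)h(s)\,ds.$$

*Proof.* We have $|u|\le(1+|v_i(s)|)(1+|v_j(s)|)$, where $v_j$ is a velocity in the motion of $Z'$. If $Z'$ has $n'$ spheres, the energy bound gives
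$$\sum_i(1+|v_i(s)|)\le Cw(\mathbf Z),\qquad 1+|v_j(s)|\le Ce^{w(Z')}/n'.$$
Use the identity in (9), and integrate in $u$ by (7). Then sum over $j$ and integrate in $\theta$ by (9). ∎

Call a family of functions $\phi^\varepsilon\ge0$ on a measure space *tight* if the following holds. For every $\delta>0$ there is a set of finite measure on which they are uniformly bounded, and outside which their integrals are at most $\delta$. Fatou's lemma then gives
$$0\le\psi^\varepsilon\le\phi^\varepsilon\quad\Longrightarrow\quad\limsup\int\psi^\varepsilon\le\int\limsup\psi^\varepsilon. \tag{10}$$

To check tightness we use the following observation.

**(B)** If $w(Z^\varepsilon(\gamma))\le R$ and $\tau(\theta)\le R$, then $\theta$ lies in a set of finite measure that does not depend on $\varepsilon$.

Indeed, $n\le R$, and by the energy bound every vector $u$ in the code satisfies $|u|\le C\sqrt R$.

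## 6. The limit equation

We prove Theorem 2(i), together with a representation of the solution. In this section, $G$ and $w$ are evaluated at $Z^0(\gamma)$.

For Borel $f\ge0$, define
$$L_f(s,x,v,a)=\sum_b\sigma_{ab}^{d-1}\int((v-v_*)\cdot\omega)_+\,f(s,x,v_*,b)\,d\omega\,dv_*,$$
$$F_t(\gamma)=\prod_if_0(z_i(0;\gamma))\exp\Big(-\int_0^tL_f(s,z_i(s;\gamma))\,ds\Big),$$
$$\Psi f(t,x,v,a)=\int_{\tau(\theta)\le t}\ \sum_{j:\,a_j=a}F_t(\theta,g_j)\,d\theta.$$
Here $g_j$ is the unique $g$ for which $(x_j,v_j)(t)=(x,v)$. The map $(x,v)\mapsto g_j$ preserves Lebesgue measure. Note that $0\le F_t\le G$.

**A fixed point.** Put $\mathcal M=e^{-m_a(\alpha|x-tv|^2+|v|^2)}$. Along a point trajectory, the quantity
$$\sum_i m_i(\alpha|x_i-tv_i|^2+|v_i|^2)$$
is constant during free flight. At a collision it changes by $(1+\alpha t^2)$ times the change in $\|\mathbf v\|^2$. So it is nonincreasing, and $e^{-H}\le\mathcal M$ at $(\theta,g_j)$.

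Since $nwe^{-H}\le Ce^{2n}$, we obtain from (9)
$$\int_{\tau\le t}\sum_{j:\,a_j=a}(wG)(\theta,g_j)\,d\theta\le C\mathcal M. \tag{11}$$
In particular $0\le\Psi f\le C\mathcal M$.

Suppose $|f-\tilde f|\le\delta(s)\mathcal M$ at each time $s$. Then $|L_f-L_{\tilde f}|\le C(1+|v|)\delta(s)$, so $|F_t-\tilde F_t|\le CwG\int_0^t\delta$. By (11), $|\Psi f-\Psi\tilde f|\le C\mathcal M\int_0^t\delta$. The Picard iterates therefore converge pointwise to a fixed point $f=\Psi f\le C\mathcal M$.

Fix this $f$ and the corresponding $F_t$. For a list $\Gamma=(\gamma_1,\dots,\gamma_k)$, put $F_t(\Gamma)=\prod_lF_t(\gamma_l)$. Differentiate the exponentials and substitute $f=\Psi f$ into $L_f$. This gives the limit hierarchy
$$F_t(\Gamma)=F_0(\Gamma)-\int\mathbf 1_{\tau(\theta)\le s\le t}\,F_s(\Gamma)\,F_s(\theta,g(c))\,d\theta\,dc. \tag{12}$$

**The fixed point solves (3).** Fix $t$ and $\varphi$, and put $\Phi(\gamma)=\sum_j\varphi(z_j(t;\gamma))$. Then
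$$\int f(t)\varphi=\int_{\tau\le t}F_t\Phi\,d\gamma=\int_{\tau\le t}F_\tau\Phi\,d\gamma-\int_{\tau\le t}(F_\tau-F_t)\Phi\,d\gamma.$$
The integrals converge absolutely by (11).

In the first term on the right, the codes of size one contribute $\int f_0\varphi_0$. Any other $\gamma$ is formed from two parts $\gamma'$ and $\gamma''$ at time $s=\tau$. For it,
$$F_\tau(\gamma)=F_s(\gamma')F_s(\gamma''),\qquad d\gamma=\tfrac12\,d\gamma'\,d\theta''\,dc.$$
Put
$$d\pi=\mathbf 1_{\max(\tau(\theta'),\tau(\theta''))<s\le t}\,F_s(\gamma')F_s(\gamma'')\,d\gamma'\,d\theta''\,dc.$$
Using (12) for the second term, we get
$$\int f(t)\varphi-\int f_0\varphi_0=\int\big[\tfrac12\Phi(\gamma)-\Phi(\gamma')\big]\,d\pi.$$

Replace the variables $(g',u)$ by the collision point $x$ and the incoming velocities $v,v_*$. The Jacobian is $1$. In these variables, $\pi$ is invariant under exchanging $\gamma'$ with $\gamma''$ and $\omega$ with $-\omega$. So the right side equals
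$$\tfrac12\int[\Phi(\gamma)-\Phi(\gamma')-\Phi(\gamma'')]\,d\pi.$$
Only the two colliding points contribute to the bracket. By the same symmetry, this equals
$$\int[\varphi_s(x,v',a_i)-\varphi_s(x,v,a_i)]\,d\pi.$$
Integrating over $(\theta',i)$ and $(\theta'',j)$ produces $f(s,x,v,a)f(s,x,v_*,b)$. This is (3).

**Uniqueness.** Let $0\le f,\tilde f\le Ce^{-\beta'|v|^2}$ be solutions on a bounded time interval. Put $\Delta(t)=\int|f-\tilde f|(t)\,e^{-|x|}\,dz$.

Test (3) with $|\varphi|\le e^{-|x|}$. Then $|\varphi_s|\le e^{-|x|+(t-s)|v|}$, and $|v'|\le3(|v|+|v_*|)$. Splitting the collision integral at $|v|+|v_*|=R\ge1$ gives
$$\Delta(t)\le CR\int_0^te^{3R(t-s)}\Delta(s)\,ds+Ce^{-\beta'R^2/4}.$$
Gronwall's lemma gives $\Delta(t)\le Ce^{CRt-\beta'R^2/4}$. Let $R\to\infty$. ∎

## 7. The hierarchy of mixed marginals

Let $\mathbf Z=(Z^1,\dots,Z^k)$ be a list of configurations with $n$ spheres in all. Put $\kappa(\mathbf Z,Y)=\min_l\kappa(Z^l,Y)$, and define
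$$U^\varepsilon_t(\mathbf Z)=\mu^{-n}\sum_{p\ge0}\frac1{p!}\int W^\varepsilon(\mathbf Z,Y)\,\mathbf 1_{\kappa(\mathbf Z,Y)>t}\,dY.$$
Then $0\le U_t^\varepsilon\le U_0^\varepsilon=\rho^\varepsilon\le G$.

These functions are the mixed marginals of the gas of clusters. Indeed, by (4) and Lemma 5, the expected counting measure of ordered $k$-tuples of distinct $t$-clusters is
$$\mu^k\,\chi_t^\varepsilon\;U_t^\varepsilon\big(Z^\varepsilon(\gamma_1),\dots,Z^\varepsilon(\gamma_k)\big)\prod_l\mathbf 1_{\tau(\theta_l)\le t}\,d\gamma_l. \tag{13}$$
Here $\chi_t^\varepsilon$ is the indicator that all $\theta_l\in\Theta^\varepsilon$ and that the $k$ motions do not touch during $[0,t]$.

**Lemma 10.** *For every $\mathbf Z$,*
$$U_t^\varepsilon(\mathbf Z)=\rho^\varepsilon(\mathbf Z)-\int\mathbf 1_{\tau(\theta)\le s\le t}\,\mathbf 1_{\theta\in\Theta^\varepsilon,\ c\text{ first}}\;U_s^\varepsilon\big(\mathbf Z,Z^\varepsilon(\theta,g(c))\big)\,d\theta\,dc. \tag{14}$$

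*Proof.* We claim that, for almost every $Y$ with $(\mathbf Z,Y)\in\mathcal D$,
$$\mathbf 1_{\kappa(\mathbf Z,Y)\le t}=\sum_{\emptyset\ne Z'\subset Y}\mathbf 1_{\tau(Z')\le s\le t}\ \mathbf 1_{\kappa((\mathbf Z,Z'),\,Y\setminus Z')>s},\qquad\text{where } s=\kappa(\mathbf Z,Z').$$
By (4) and (d), a term equals $1$ exactly when $s=\kappa(\mathbf Z,Y)\le t$ and $Z'$ is the only $s$-cluster of $Y$ that touches $\mathbf Z$ at time $s$. Since ties are null, the claim follows.

Integrating against $W^\varepsilon$ gives
$$\rho^\varepsilon(\mathbf Z)-U^\varepsilon_t(\mathbf Z)=\sum_{n'\ge1}\frac{\mu^{n'}}{n'!}\int\mathbf 1_{\tau(Z')\le s\le t}\,U_s^\varepsilon(\mathbf Z,Z')\,dZ'.$$
The integrand vanishes when $s=0$. Apply Lemma 5 and then Lemma 4. ∎

Lemmas 9 and 10 give, for $t_1\le t_2\le T$,
$$0\le U^\varepsilon_{t_1}(\mathbf Z)-U^\varepsilon_{t_2}(\mathbf Z)\le C\,(wG)(\mathbf Z)\,\big(\Lambda(t_2)-\Lambda(t_1)\big). \tag{15}$$

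A *regular sequence* with limit $\Gamma=((\theta_l,g_l))_{l\le k}$ is a sequence of lists $\mathbf Z^\varepsilon=(Z^\varepsilon(\theta_l,g_l^\varepsilon))_{l\le k}$ such that:

* each $\theta_l$ is simple, and $g_l^\varepsilon\to g_l$;
* the points of the trajectories of $\Gamma$ are distinct except at finitely many positive times.

**Proposition 11.** *For every regular sequence, $U_t^\varepsilon(\mathbf Z^\varepsilon)\to F_t(\Gamma)$ uniformly in $t\in[0,T]$.*

*Proof.* For finite $t\le T$, put $D_t=\limsup|U_t^\varepsilon(\mathbf Z^\varepsilon)-F_t(\Gamma)|$. Then $D_t\le G(\Gamma)$. We compare (14) with (12). The initial terms converge by (H).

*Pointwise behaviour.* Consider almost any $(\theta,c)$ with $s>\tau(\theta)$. By Lemmas 6 and 7, adding $Z^\varepsilon(\theta,g(c))$ to $\mathbf Z^\varepsilon$ gives a regular sequence, and $\theta\in\Theta^\varepsilon$ for small $\varepsilon$.

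Moreover, $c$ is first for small $\varepsilon$. Indeed, on a fixed time interval ending at $s$, the spheres $i$ and $j$ move freely with relative velocity $u$, and $u\cdot\omega>0$. By Lemma 6, all other distances between old and new spheres on $[0,s]$ are bounded below.

*Tightness.* The integrands in (14) and (12) are at most $CG(Z')$, where $Z'$ is the added configuration. By Lemma 9, the region $w(Z')>R$ contributes at most $Ce^{-R}$. On the rest, $|u|\le C_R$, and by (B) the pair $(\theta,c)$ lies in a fixed set of finite measure.

So (10) gives
$$D_t\le\int\mathbf 1_{\tau(\theta)\le s\le t}\,D_s^{\theta,c}\,d\theta\,dc, \tag{16}$$
where $D^{\theta,c}$ refers to the enlarged sequence.

*Iteration.* Suppose that $D_s=0$ for all $s\le t_0$ and all regular sequences. This holds for $t_0=0$. Fix an integer $N\ge1$. We claim that, for $0\le p\le N$, $t\ge t_0$ and all regular sequences,
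$$D_t\le G(\Gamma)\,e^{pw(\Gamma)/N}\,\frac{(CN(t-t_0))^p}{p!},$$
where $C$ is the constant of Lemma 9. The case $p=0$ is known. The step from $p$ to $p+1$ follows from (16), Lemma 9 with $\varepsilon=0$, and the inequalities $h\le1$ and $w\le Ne^{w/N}$.

Taking $p=N$ gives $D_t\le Ge^w\,(Ce(t-t_0))^N$. So $D_t=0$ whenever $t-t_0<1/(Ce)$. Repeating this argument covers every finite $t\le T$.

Finally, by (15), the functions $U_t^\varepsilon(\mathbf Z^\varepsilon)$ are uniformly Lipschitz in the variable $\Lambda(t)$. This variable ranges over a bounded interval, so the convergence is uniform. ∎

## 8. Proof of Theorem 2(ii) and (iii)

Mark one sphere $j$ in a cluster. Replace the variable $g$ by the initial position and velocity $y=(x,v)$ of that sphere. For fixed $(\theta,j)$ this is a translation. We write $\hat\gamma=(\theta,j,y)$, with measure $d\hat\gamma=d\theta\,dy$ summed over $j$. Let $Z^\varepsilon(\hat\gamma)$ be the corresponding configuration, for $\varepsilon\ge0$.

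If $\theta$ is $\varepsilon$-tame, the marked sphere follows *exactly* the same path as the marked point. This is because inflation does not change velocities.

For $\varepsilon\ge0$, put
$$\phi^\varepsilon(\hat\gamma)=G(Z^\varepsilon(\hat\gamma))\ \mathbf 1_{\tau(\theta)\le T}\ \mathbf 1_{\{x_j\text{ visits }B\text{ during }[0,T]\}}.$$

**For each $p$, the family $n^p\phi^\varepsilon$ is tight.** We first check that $\int w^{p+1}\phi^\varepsilon d\hat\gamma\le C_p$.

* If $\alpha=1$, this follows directly from (9).
* If $\alpha=0$, then $T<\infty$ and $H$ does not depend on $x$. A visit to $B$ forces $|x|\le C(1+\sqrt H)$. Integrate in $x$, and then use (9).

So the region $w>R$ contributes $O(1/R)$. By (9), the contribution of $\tau>R$ also tends to $0$ uniformly. On the remaining region, $|y|\le C_R$ and (B) applies. This proves tightness.

**Proof of (iii).** A sphere that has become exceptional by time $t$ lies in a $t$-cluster whose code is not $\varepsilon$-tame. By (13), the expected number of such spheres starting in $B$ is at most
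$$\mu\int\phi^\varepsilon\,\mathbf 1_{\theta\text{ not }\varepsilon\text{-tame}}\,d\hat\gamma.$$
This bound does not depend on $t\le T$. It is $o(\mu)$ by Lemma 7 and (10).

**Proof of (ii).** Consider first the $k$-tuples of spheres in $B$ that occupy only $k'<k$ clusters. By (13), they contribute to $\rho_k^\varepsilon(t)$ a mass at most
$$C_k\,\mu^{k'-k}\Big(\int n^k\phi^\varepsilon\,d\hat\gamma\Big)^{k'}=O(\mu^{-1}).$$

The contribution of tuples in $k$ distinct clusters is the image of
$$\chi_t^\varepsilon\,U_t^\varepsilon\prod_l\mathbf 1_{\tau(\theta_l)\le t}\,d\hat\gamma_l$$
under the map giving the states of the marked spheres at time $t$. Since $f=\Psi f$, the measure $f(t)^{\otimes k}$ is the image of
$$F_t\prod_l\mathbf 1_{\tau(\theta_l)\le t}\,d\hat\gamma_l$$
under the map giving the states of the marked points.

Let $\Omega^\varepsilon$ be the set where all $k$ codes are $\varepsilon$-tame and the $k$ motions never touch. On $\Omega^\varepsilon$ the two maps coincide, and $\chi_t^\varepsilon=1$. So the supremum in (ii) is at most
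$$O(\mu^{-1})+\int_{\Omega^\varepsilon\cap\{(\phi^0)^{\otimes k}>0\}}\ \sup_{t\le T}|U_t^\varepsilon-F_t|\ +\ \int_{(\Omega^\varepsilon)^c}\big[(\phi^\varepsilon)^{\otimes k}+(\phi^0)^{\otimes k}\big].$$
Both integrands are bounded by the tight family $(\phi^\varepsilon)^{\otimes k}+(\phi^0)^{\otimes k}$.

For almost every tuple, the codes are simple and the $k$ point trajectories never meet one another. Indeed, a meeting confines a relative translation to a finite union of polygonal curves. Such trajectories stay a positive distance apart. So the tuple lies in $\Omega^\varepsilon$ for small $\varepsilon$, and it defines a regular sequence.

By Proposition 11 and (10), both integrals tend to $0$. ∎

## 9. Proof of Theorem 3

We need an open set of collapsing triples that have had no collision in the past. The mechanism is the nearly linear collapse of [19, 8]. We include a short verification.

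**Three spheres of diameter one.** Label them $0,1,2$, and put $y_i=x_i-x_0$ and $u_i=v_i-v_0$. Fix a unit vector $\mathbf e$. Consider states just before a collision of $0$ and $1$, lying in a small neighbourhood $\mathcal O\subset S^{d-1}\times\mathbb R^{4d}$ of
$$y_1=\mathbf e,\qquad y_2=-(1+10^{-4})\mathbf e,\qquad v_0=0,\qquad v_1=-\mathbf e,\qquad v_2=\mathbf e.$$
All three distances are decreasing, so the backward free flight has no contact.

In the future, the energy bound gives $|u_i|^2\le5$. Hence, for a time $0.005$, spheres $1$ and $2$ stay apart, and
$$\eta:=-\tfrac{1+r}2\,y_1\cdot y_2\in[0.47,\,0.54].$$

Just after a collision of $0$ and $1$, put
$$a=y_1\cdot u_1,\qquad b=-y_2\cdot u_2,\qquad\delta=\tfrac12(|y_2|^2-1).$$
After the first collision we have $1<b<2$ and
$$0<a\le b/25,\qquad0<\delta\le10^{-3}b^2. \tag{17}$$

Assume (17). Then sphere $1$ recedes from sphere $0$. Sphere $2$ hits sphere $0$ with normal speed
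$$\tilde b=(b^2-2|u_2|^2\delta)^{1/2}\in[0.99b,\,b],$$
after a time
$$t'=\frac{2\delta}{b+\tilde b}\le1.01\,\frac\delta b\le1.01\cdot10^{-3}\,b.$$
Just before this collision, $y_1\cdot u_1=\tilde a:=a+|u_1|^2t'\le0.05b$.

After the collision, exchange the labels $1$ and $2$. By (1), the new quantities satisfy
$$0<a'=r\tilde b\le0.01b,\qquad b'=\eta\tilde b-\tilde a\in[0.4b,\,0.54b],\qquad0<\delta'\le\tilde at'\le0.051\,\delta.$$
So (17) holds again. The flight times sum to at most $1.01\cdot10^{-3}\cdot2/0.46<0.005$. Hence every state in $\mathcal O$ collapses within time $0.005$.

**Counting triples in the gas.** Choose a point $(\bar x,\bar v)$ near which $f_0$ is bounded below. Fix a small $\lambda>0$. It suffices to treat small $t$, and we may assume $A\Lambda(t)\le c_*$.

Take $x$ near $\bar x$, a time $s\in(t/4,t/2)$, and a state in $\mathcal O$. Consider the triple with velocities $\bar v+\lambda v_i$ whose free flight reaches the positions $x+\varepsilon y_i$ at time $s$, where $y_0=0$. Evolved alone, it collapses by time $s+0.005\,\varepsilon/\lambda$, which is less than $t$ for small $\varepsilon$.

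This parametrisation is injective, because $s$ is the first contact time. As in Lemma 4, its Jacobian is $\varepsilon^{2d-1}J$, where $J>0$ is bounded and does not depend on $\varepsilon$. As $\varepsilon\to0$, the initial positions tend to three distinct points. At the limiting configuration, $f_0^{\otimes3}$ is bounded below uniformly for small $t$. Let $I>0$ be the integral of $Jf_0^{\otimes3}$ over the parameters.

Let $\mathcal N$ count the ordered triples of this form that are $t$-clusters of the gas. If $\mathcal N>0$, a collapse occurs before time $t$. We have
$$\mathbb E\mathcal N=\mu^3\varepsilon^{2d-1}\int JU_t^\varepsilon=\varepsilon^{2-d}\int JU_t^\varepsilon.$$
By (15), $\rho^\varepsilon-Ct\le U_t^\varepsilon\le\rho^\varepsilon$ on these triples. Therefore
$$(1-C't)\,I-o(1)\le\varepsilon^{d-2}\,\mathbb E\mathcal N\le I+o(1),$$
where $C'$ does not depend on $t$.

Two counted triples are either disjoint or reorderings of each other. Bounding the disjoint pairs by $\rho^\varepsilon$ and using (H),
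$$\mathbb E\mathcal N^2\le6\,\mathbb E\mathcal N+\varepsilon^{2(2-d)}\big(I^2+o(1)\big).$$
Since $d\ge3$, we have $\varepsilon^{2-d}\to\infty$. The Cauchy–Schwarz inequality gives
$$\liminf_{\varepsilon\to0}\mathbb P(\mathcal N>0)\ge\liminf_{\varepsilon\to0}\frac{(\mathbb E\mathcal N)^2}{\mathbb E\mathcal N^2}\ge(1-C't)^2.$$

The probability of a collapse before a given time is nondecreasing in that time. Applying the last bound with arbitrarily small $t$ proves the theorem. ∎

## References

1. I. Ampatzoglou, J. K. Miller, N. Pavlović, *A rigorous derivation of a Boltzmann system for a mixture of hard-sphere gases*, SIAM J. Math. Anal. 54 (2022).
2. P. Ballard, *The dynamics of discrete mechanical systems with perfect unilateral constraints*, Arch. Ration. Mech. Anal. 154 (2000).
3. T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, *Cluster expansion for a dilute hard sphere gas dynamics*, arXiv:2205.04110.
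4. R. Castorrini, T. Dolmaire, *Four collapsing one-dimensional particles: a dynamical system approach of the spherical billiard reduction*, arXiv:2512.24812.
5. Y. Deng, Z. Hani, X. Ma, *Long time derivation of the Boltzmann equation from hard sphere dynamics*, arXiv:2408.07818.
6. Y. Deng, N. Jiang, Y. Wu, *Long time derivation of the Boltzmann equation from dynamics of short-range potentials*, arXiv:2611.20208.
7. T. Dolmaire, A. Nota, *Boltzmann–Grad limit for the inelastic Lorentz gas: Part I*, arXiv:2511.02934.
8. T. Dolmaire, J. J. L. Velázquez, *Collapse of inelastic hard spheres in dimension $d\ge2$*, arXiv:2402.13803.
9. T. Dolmaire, J. J. L. Velázquez, *An Alexander-like theorem for a particle model with inelastic collisions*, arXiv:2403.02162.
10. V. I. Gerasimenko, *On derivation of kinetic equations for granular media: brief survey*, mp_arc 19-57.
11. R. Illner, *On the number of collisions in a hard sphere particle system in all space*, Transport Theory Statist. Phys. 18 (1989).
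12. R. Illner, M. Pulvirenti, *Global validity of the Boltzmann equation for two- and three-dimensional rare gas in vacuum: erratum and improved result*, Comm. Math. Phys. 121 (1989).
13. A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
14. O. E. Lanford, *Time evolution of large classical systems*, Lecture Notes in Physics 38, Springer, 1975.
15. S. Mischler, C. Mouhot, B. Wennberg, *A new approach to quantitative propagation of chaos for drift, diffusion and jump processes*, Probab. Theory Related Fields 161 (2015).
16. J. J. Moreau, *Unilateral contact and dry friction in finite freedom dynamics*, in Nonsmooth Mechanics and Applications, Springer, 1988.
17. OpenAI, *The Boltzmann–Grad limit for stable radial potentials on regular kinetic intervals*, preprint, github.com/openai/math, September 2026.
18. C. Qi, *Boltzmann equation and hard sphere gas with singular initial data: well-posedness, kinetic limit, and weak stability*, arXiv:2610.31570.
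19. T. Zhou, L. P. Kadanoff, *Inelastic collapse of three particles*, Phys. Rev. E 54 (1996).
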